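# Analyticity of the pressure and eigenfunctions of the transfer operator for long-range pair potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study one-dimensional potentials with a smooth pair interaction decaying like $n^{-\alpha}$, $1<\alpha\le 2$, and an arbitrary finite-range part. No assumption is made on the sign of the couplings or on the temperature. We prove that finite susceptibility at a single point forces the pressure to be analytic near that point. This covers all external fields outside a closed set of measure zero, and all fields if the tail of the interaction is antiferromagnetic. At every such point the whole-line and half-line Gibbs measures are unique, and the equilibrium state is a $g$-measure. We also give a necessary and sufficient condition for the transfer operator to have an integrable eigenfunction there.

## 1. Introduction

Let $E$ be a finite alphabet and let $S$ be the shift on $X_+=E^{\mathbb Z_+}$. The pressure of a continuous potential $\phi$ is
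$$P(\phi)=\sup\{\mathfrak h(\tau)+\tau(\phi):\ \tau\in\mathcal M_{1,S}\},$$
where $\mathcal M_{1,S}$ is the set of invariant probability measures and $\mathfrak h$ is the entropy. The maximisers are the *equilibrium states*. They are usually studied through the transfer operator
$$\mathcal L_\phi f(x)=\sum_{a\in E}e^{\phi(ax)}f(ax).$$
Its adjoint always has an *eigenprobability* $\nu$, meaning $\mathcal L_\phi^*\nu=e^{P(\phi)}\nu$. An eigenfunction for the eigenvalue $e^{P(\phi)}$ exists in $L^1(\nu)$ exactly when some equilibrium state has a density with respect to $\nu$. Below, "eigenfunction" always refers to this eigenvalue.

For pair couplings with $\sum_n n|J(n)|<\infty$ the theory is complete. The Gibbs measure is unique, there is a continuous eigenfunction [Ru, Wa], and the pressure is analytic [Do, CO]. The standard example outside this class is the Dyson potential
$$\phi(x)=hx_0+\beta\sum_{n\ge1}\frac{x_0x_n}{n^\alpha},\qquad E=\{\pm1\},\quad 1<\alpha\le2. \tag{1.1}$$
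For $h=0$ it has a phase transition at some $\beta_c\in(0,\infty)$ [Dy, FS], and at low temperature its equilibrium states can fail to be $g$-measures [BEEL]. The following is known about its eigenfunctions.

**Theorem 1.1** ([EFMV, JOP, M1, M2]). *Let $\phi$ be given by (1.1) with $\beta>0$.*

1. *If $h=0$ and $\beta<\beta_c$, there is an integrable eigenfunction. It is continuous if $\alpha>3/2$.*
2. *If $h\neq0$, $\alpha>3/2$, and $\beta$ is small or $|h|$ is large, there is an integrable eigenfunction but no continuous one.*

The proofs use Dobrushin's uniqueness condition or ferromagnetic correlation inequalities. They do not say what happens for a long-range potential to which neither tool applies. We show that one thermodynamic quantity, the response of the pressure to a uniform field, decides the matter.

Fix $\alpha\in(1,2]$, an integer $r\ge0$, and a map $u:E\to\mathbb R^d$ whose image lies in no affine hyperplane. Write $u_i=u(x_i)$. Let $\mathcal J_\alpha$ be the Banach space of sequences of real $d\times d$ matrices $J(n)$, $n\geq1$, with $J(n)\to0$ and
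$$\|J\|_\alpha=\sup_n n^{\alpha+2}\|\nabla^2J(n)\|<\infty,\qquad \nabla^2J(n)=J(n+2)-2J(n+1)+J(n).$$
We consider the potentials
$$\phi=\psi+h\cdot u_0+\sum_{n\ge1}u_0\cdot J(n)u_n, \tag{1.2}$$
where $\psi$ is any real function of $x_0,\dots,x_r$, $h\in\mathbb R^d$, and $J\in\mathcal J_\alpha$. The triples $(\psi,h,J)$ form a Banach space $\mathcal P$. It includes power-law Ising, Potts and clock chains of either sign, at any temperature, with any finite-range modification.

For $\tau\in\mathcal M_{1,S}$ put $\mathcal D(\tau)=P(\phi)-\mathfrak h(\tau)-\tau(\phi)\ge0$, and define
$$\delta_n=\sup\{|\tau(u_0)-\tau'(u_0)|:\ \mathcal D(\tau),\mathcal D(\tau')\le1/n\}.$$

**Theorem A.** *For a potential of the form (1.2), the following are equivalent.*

1. $\sum_{n\ge1}n^{1-\alpha}\delta_n^2<\infty$.
2. *For some $p>2/\alpha$, as $t\to0$ in $\mathbb R^d$,*
$$P(\phi+t\cdot u_0)+P(\phi-t\cdot u_0)-2P(\phi)=O(|t|^p).$$
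3. *The pressure is real-analytic on a neighbourhood of $\phi$ in $\mathcal P$.*

We call $\phi$ *non-critical* if these conditions hold, and *critical* otherwise. Finite susceptibility is condition 2 with $p=2$. The next theorem shows that critical potentials are rare.

**Theorem B.**

1. *Fix $\psi$ and $J$. The fields $h$ for which $\phi$ is critical form a closed set of Hausdorff dimension at most $d-2+2/\alpha$. In particular, this set has Lebesgue measure zero.*
2. *Suppose that $\sum_n n\|J(n)+\beta n^{-\alpha}\mathrm{Id}\|<\infty$ for some $\beta>0$. Then $\phi$ is non-critical for every $\psi$ and every $h$.*

The last theorem extends Ruelle's theorem to all non-critical potentials.

**Theorem C.** *Let $\phi$ be non-critical.*

1. *There is a unique Gibbs measure $\mu$ on $E^{\mathbb Z}$ and a unique eigenprobability $\nu$. The restriction $\mu_+$ of $\mu$ to $\mathbb Z_+$ is the unique equilibrium state.*
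2. *The measure $\mu_+$ is a $g$-measure for a continuous $g>0$ with $\operatorname{var}_ng=O(n^{1-\alpha})$. The measure $\mu$ is equivalent to the product of its marginals on $-\mathbb N$ and $\mathbb Z_+$, and it is weak Bernoulli.*
3. *Put $m=\mu(u_0)$ and $b_j=\sum_{n>j}J(n)^Tm$. If $\sum_j|b_j|^2<\infty$, then $\mathcal L_\phi$ has an eigenfunction $f_+=d\mu_+/d\nu$, unique in $L^1(\nu)$ up to a scalar, and $f_+^{\pm1}\in L^p(\nu)$ for all $p<\infty$. If $\sum_j|b_j|^2=\infty$, then $\mu_+\perp\nu$ and there is no integrable eigenfunction.*
4. *If $\alpha>3/2$, then*
$$f_+=k_+\exp\sum_{j\ge0}b_j\cdot(u_j-m)$$
*with $k_+$ continuous and positive. There is a continuous eigenfunction if and only if $\sum_j|b_j|<\infty$.*

**Remark 1.2.**

(i) Condition 1 of Theorem A is Ruelle's condition with the spins replaced by their thermodynamic fluctuation $\delta_n$. The theorem excludes weak phase transitions: the pressure is analytic as soon as it is twice differentiable in the field. This fails for general many-body interactions [FF]. The exponent $2/\alpha$ is the one predicted for the critical Dyson ferromagnet with $3/2<\alpha<2$ [FMN]. We therefore expect it to be optimal in that range, but we do not prove this.

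(ii) Giuliani, Lebowitz and Lieb [GLL] raised the problem of uniqueness at positive temperature for the Ising chain with a nearest-neighbour ferromagnetic coupling and a competing antiferromagnetic tail $n^{-\alpha}$. Theorems B(2) and C(1) solve it, in every field. Uniqueness was known for the purely antiferromagnetic chain; see [BS, Ke1, Ke2] and the discussion in [GLL]. For the competing model, the spontaneous magnetisation was known to vanish [BCK].

(iii) The potential (1.1) is non-critical for all $\beta<0$ by Theorem B(2). It is also non-critical for $\beta>0$ and $h\ne0$, by the Lee–Yang theorem [LY]. In these cases $m=0$ if and only if $h=0$. Indeed, the pressure is even in $h$, so $m=0$ would make $\mu$ a Gibbs measure for the field $-h$ as well.

Hence, for $\beta\ne0$ and $h\ne0$, an integrable eigenfunction exists exactly when $\alpha>3/2$, and it is never continuous. This confirms the expectations in [M1, Remark 1.2]. Theorem C(4) makes precise, for general potentials, the analogy drawn there with the product-type potentials of [CDLS].

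(iv) We say nothing about eigenfunctions of critical potentials. For $\alpha\le3/2$ we do not address the continuity of $f_+$.

The main step is Proposition 3.3. Once the mean field is subtracted, the interaction across a cut is unbounded, but under condition 1 of Theorem A it has all exponential moments, uniformly in the volume. This replaces Ruelle's bounded cut energy.

Several other ingredients adapt earlier ideas. The expansion around a Markov chain of long blocks follows the strategy of Cassandro and Olivieri [CO]. The proof of Theorem B(2) combines the breaking up of phases by a repulsive tail [vE, BCK] with a relative entropy comparison in the spirit of [BLP]. Obtaining eigenfunctions by comparing the line with two half-lines is the method of [EFMV, JOP].

The paper is organised as follows. Section 2 introduces the centred interaction and bounds the energy across a cut. Section 3 draws the consequences of condition 1 of Theorem A. Section 4 constructs the block expansion. Sections 5, 6 and 7 prove Theorems A, B and C.

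## 2. Specifications and interactions

The potential (1.2) comes from the interaction $\Phi$ on $\mathbb Z$ with terms $-\psi\circ S^i$, $-h\cdot u_i$ and $-u_i\cdot J(j-i)u_j$ for $i<j$. Since
$$J(n)=\sum_{k,l\ge0}\nabla^2J(n+k+l), \tag{2.1}$$
we have $\|J(n)\|\le C\|J\|_\alpha n^{-\alpha}$, so $\Phi$ is uniformly absolutely convergent. We write $\gamma_\Lambda(\cdot|\eta)$ for its specification, and we identify invariant measures on $E^{\mathbb Z}$ and on $X_+$. We use four standard facts.

- **(F1)** The equilibrium states of $\phi$ are the invariant Gibbs measures of $\Phi$ [Ge, Theorem 15.39].
- **(F2)** The eigenprobabilities are the Gibbs measures of the restriction of $\Phi$ to $\mathbb Z_+$ [CLS], [EFMV, §2.2].
- **(F3)** Let $\nu$ be an eigenprobability and $f$ a probability density with respect to $\nu$. Then $f\nu$ is invariant if and only if $f$ is an eigenfunction, and in that case $f\nu$ is an equilibrium state [EFMV, Proposition 3.1].
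- **(F4)** If a sequence of specifications converges uniformly, then weak limits of their Gibbs measures, or of their finite-volume Gibbs distributions in growing volumes, are Gibbs for the limit [Ge, Theorem 4.17].

Fix an equilibrium state $\mu$, and put $m=\mu(u_0)$ and $v_i=u_i-m$. For a finite interval $I$ define $M_I=\sum_{i\in I}v_i$ and
$$H_I=\sum_{[i,i+r]\subset I}\psi\circ S^i+\sum_{i\in I}(\tilde h\cdot v_i-c_0)+\sum_{i<j,\ i,j\in I}v_i\cdot J(j-i)v_j,$$
where $\tilde h=h+\sum_n(J(n)+J(n)^T)m$. These centred weights define the same specification on $\mathbb Z$ as $\Phi$. We choose the constant $c_0$ so that
$$\lim_{n\to\infty} n^{-1}\tau(H_{[0,n)})=\tau(\phi)-P(\phi)\qquad(\tau\in\mathcal M_{1,S}). \tag{2.2}$$
The variational principle then gives
$$\lim_{n\to\infty}\frac1n\log\sum e^{H_{[0,n)}+t\cdot M_{[0,n)}}=\Pi(t):=\sup_\tau\{t\cdot\tau(v_0)-\mathcal D(\tau)\},\qquad \Pi(0)=0. \tag{2.3}$$
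Here and below, an unlabelled sum runs over the configurations in the interval.

Put $Z_I=\sum e^{H_I}$ and $\nu_I=e^{H_I}/Z_I$. For a probability measure $\rho$, let $F_I(\rho)=\operatorname{Ent}(\rho|_I)+\rho(H_I)$, where $\operatorname{Ent}$ is the Shannon entropy. For any function $G$ on $E^I$,
$$F_I(\rho)+\rho(G)\le\log\sum e^{H_I+G}, \tag{2.4}$$
with equality when $\rho|_I\propto e^{H_I+G}$. The constants $C,c>0$ may change from line to line. They never depend on the intervals.

Let $I_k^-$ and $I_k^+$ consist of the first and the last $\min(k,|I|)$ sites of $I$, respectively. For $g\ge0$ put
$$Q_{I,g}=\sum_{k\ge1}\frac{|M_{I_k^-}|^2+|M_{I_k^+}|^2}{(g+k)^{\alpha+1}},\qquad Q_I=1+Q_{I,0}.$$
If $I$ lies to the left of $I'$, put $W(I,I')=\sum_{i\in I,\,j\in I'}v_i\cdot J(j-i)v_j$.

**Lemma 2.1.** *There is a constant $C_0$ with the following properties.*

1. *If $g$ sites lie between $I$ and $I'$, then $|W(I,I')|\le C_0(Q_{I,g}+Q_{I',g})$.*
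2. *If $|I|=L$ and $I'=I+jL$ with $j\ge2$, then $|W(I,I')|\le C_0j^{-\alpha}(Q_{I,L}+Q_{I',L})$.*
3. *Let $I$ be split into intervals $I_1,\dots,I_N$, where either $N\le3$ or all lengths are equal. Then $|H_I-\sum_kH_{I_k}|\le C_0\sum_kQ_{I_k}$.*

*Proof.* By (2.1),
$$W(I,I')=\sum_{k,l\ge1}M_{I_k^+}\cdot\nabla^2J(g+k+l-1)\,M_{(I')_l^-}.$$
Apply $2|y||y'|\le|y|^2+|y'|^2$ and sum over the free index. This gives part 1.

For part 2 it suffices to show $Q_{I,(j-1)L}\le Cj^{-\alpha}Q_{I,L}$. For $k<L$, use $(j-1)L+k\ge j(L+k)/4$. For $k\ge L$ the numerator is the constant $2|M_I|^2$, and
$$\sum_{k\ge L}((j-1)L+k)^{-\alpha-1}\le Cj^{-\alpha}\sum_{k\ge L}(L+k)^{-\alpha-1}.$$

Part 3 follows from parts 1 and 2, because at most $r$ translates of $\psi$ cross each cut. ∎

Apply part 3 to $N$ consecutive translates of $I$, let $N\to\infty$, and use (2.3). We obtain
$$\sum e^{H_I-C_0Q_I+t\cdot M_I}\le e^{|I|\,\Pi(t)},\qquad \sum e^{H_I+C_0Q_I}\ge1. \tag{2.5}$$

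## 3. The fluctuation condition and its corollaries

Fix $q>2$ with $2/q>2-\alpha$. Call an integer *dyadic* if it belongs to $\{1,2,4,\dots\}$, and define
$$s_n=n^{1-1/q}\max\{k^{1/q}\delta_k:\ k\le n,\ k\text{ dyadic}\},\qquad\Sigma=\sum_{n\ge1}n^{-\alpha-1}s_n^2.$$
The sequence $s_n$ is increasing. It is positive, because mixing $\mu$ with a little of a suitable point mass shows that $\delta_1>0$. A dyadic $k$ is a *record* if $s_k=k\delta_k$.

**Lemma 3.1.** *The three sums $\Sigma$, $\sum_{k\text{ record}}k^{2-\alpha}\delta_k^2$ and $\sum_nn^{1-\alpha}\delta_n^2$ converge or diverge together.*

*Proof.* The maximum in the definition of $s_n$ is attained at a record. Since $1-\alpha-2/q<-1$,
$$\Sigma\le\sum_{k\text{ record}}k^{2/q}\delta_k^2\sum_{n\ge k}n^{1-\alpha-2/q}\le C\sum_{k\text{ record}}k^{2-\alpha}\delta_k^2.$$
Since $\delta_n$ is non-increasing, the last sum is at most $C\sum_n n^{1-\alpha}\delta_n^2$. Finally, $s_n\ge n\delta_n/2$. ∎

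The next lemma holds whether or not these sums converge.

**Lemma 3.2.** *For every interval $I$ and every probability measure $\rho$,*
$$F_I(\rho)+c\,\rho\big((|M_I|/s_{|I|})^q\big)\le C\rho(Q_I). \tag{3.1}$$

*Proof.* Let $n=|I|$. We first show that every $\tau\in\mathcal M_{1,S}$ satisfies
$$n|\tau(v_0)|\le Cs_n(1+n\mathcal D(\tau))^{1/q}.$$
If $\mathcal D(\tau)\le1$, let $k$ be the largest dyadic number not exceeding $\min(n,1/\mathcal D(\tau))$. Then $n|\tau(v_0)|\le n\delta_k\le s_n(n/k)^{1/q}$, which gives the bound. If $\mathcal D(\tau)>1$, use $n|\tau(v_0)|\le Cn\delta_1\le Cs_nn^{1/q}$.

By Young's inequality, it follows that $n\Pi(t)\le1+C(|t|s_n)^{q/(q-1)}$. Insert this in (2.5) and apply Chernoff's bound to each coordinate of $M_I$. The measure with weights $e^{H_I-C_0Q_I}$ then gives mass at most $Ce^{-cy^q}$ to the set $\{|M_I|\ge ys_n\}$, for every $y\ge0$. Hence, with a smaller $c$,
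$$\sum\exp\big(H_I-C_0Q_I+c(|M_I|/s_n)^q\big)\le C.$$
Now apply (2.4) and use $Q_I\ge1$. ∎

When $\Sigma<\infty$, put
$$\omega_n=\sum_{k\ge1}(n+k)^{-\alpha-1}s_k^2,\qquad U_I=Q_I+\omega_{|I|}^{-1}\,Q_{I,|I|}.$$
By dominated convergence, $\omega_n\to0$.

**Proposition 3.3.** *Suppose $\Sigma<\infty$. Then $c\le Z_I\le C$ for all $I$, and $\sup_I\nu_I(e^{\lambda U_I})<\infty$ for every $\lambda$.*

*Proof.* Let $\lambda\ge C_0$. Put $A=\log\sum e^{H_I+\lambda U_I}$ and $\rho=e^{H_I+\lambda U_I-A}$. By (2.4) and (2.5),
$$0\le A=F_I(\rho)+\lambda\rho(U_I).$$
Define the finite number
$$Y=\max_{D\subset I}\rho\big((|M_D|/s_{|D|})^q\big),$$
where $D$ runs over subintervals. Then $\rho(|M_D|^2)\le Y^{2/q}s_{|D|}^2$ for every $D$. Since $s_n$ is increasing,
$$\rho(Q_D)\le1+2\Sigma\, Y^{2/q}\quad\text{for all }D\subset I,\qquad\rho(U_I)\le C(1+Y^{2/q}).$$

Choose $D$ attaining the maximum, and split $I$ into $D$ and at most two other intervals. Use the subadditivity of entropy and Lemma 2.1(3), and then apply (3.1) to each piece. This gives
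$$F_I(\rho)\le C(1+Y^{2/q})-cY.$$
Therefore
$$0\le A\le C(1+\lambda)(1+Y^{2/q})-cY.$$
Since $q>2$, the right side is bounded above by a constant depending only on $\lambda$ and $\phi$.

In particular $Z_I\le C$. By (2.5) and the Cauchy–Schwarz inequality, $1\le Z_I\sum e^{H_I+2C_0Q_I}\le CZ_I$. Both assertions follow. ∎

## 4. Construction of the block expansion

Throughout this section $\Sigma<\infty$. For $L>r$, let $B_k=[kL,(k+1)L)$, and let $\xi_k\in E^L$ be the configuration in $B_k$. Put
$$\nu_0=\nu_{B_0},\qquad U=U_{B_0},\qquad U_k=U(\xi_k),\qquad w=e^{C_0U}.$$
For a finite interval $K\subset\mathbb Z$ and $\Lambda=\bigcup_{k\in K}B_k$, write
$$H_\Lambda=\sum_kH_{B_k}+\sum_kW_1(\xi_k,\xi_{k+1})+\sum_{k<l}V^0_{kl}(\xi_k,\xi_l). \tag{4.1}$$
Here $W_1=H_{B_0\cup B_1}-H_{B_0}-H_{B_1}$, $V^0_{kl}=W(B_k,B_l)$ for $l\ge k+2$, and $V_{kl}^0=0$ otherwise. By Lemma 2.1,
$$|W_1(\xi_k,\xi_{k+1})|\le C_0(U_k+U_{k+1}),\qquad|V^0_{kl}|\le C_0\,\omega_L\,|k-l|^{-\alpha}(U_k+U_l). \tag{4.2}$$

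The constants in Lemma 4.1 and Proposition 4.2 **do not depend on $L$**.

**Lemma 4.1.** *There are positive functions $e_\pm$ on $E^L$ and a stationary Markov chain $(\xi_k)$ whose law on any $K=[k_1,k_2]$ is proportional to*
$$e_-(\xi_{k_1})\,e_+(\xi_{k_2})\prod_k\nu_0(\xi_k)\prod_ke^{W_1(\xi_k,\xi_{k+1})}.$$
*Its one-site law $\pi$ satisfies $\pi(e^{\lambda U})\le C(\lambda)$ for all $\lambda$. For some $a>0$, its $n$-step transition densities $p_n$ with respect to $\pi$ satisfy*
$$|p_n(\xi,\xi')-1|\le Ce^{-4an}w(\xi)^4w(\xi')^4\qquad(n\ge1). \tag{4.3}$$

*Proof.* Consider the kernel $T=e^{W_1}$ on $L^2(\nu_0)$. Let $\lambda_0$ be its Perron eigenvalue, and let $e_+$ and $e_-$ be the positive right and left eigenvectors of norm one. We have
$$w(\xi)^{-1}w(\xi')^{-1}\le T(\xi,\xi')\le w(\xi)w(\xi').$$
Hence $\nu_0(w^{-2})\le\lambda_0\le\nu_0(w^2)$, and Proposition 3.3 gives $c\le\lambda_0\le C$.

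The eigenvalue equation gives $e_\pm\le Cw$ and $e_\pm\ge cw^{-1}\nu_0(e_\pm/w)$. Moreover,
$$1=\nu_0(e_\pm^2)^2\le\nu_0(e_\pm/w)\,\nu_0(e_\pm^3w)\le C\nu_0(e_\pm/w).$$
So $c/w\le e_\pm\le Cw$.

Take $\pi\propto e_-e_+\nu_0$ and
$$p_1(\xi,\xi')=\frac{\nu_0(e_-e_+)\,T(\xi,\xi')}{\lambda_0\,e_+(\xi)\,e_-(\xi')}.$$
This chain has the stated law and the stated moments, and
$$c\,w(\xi)^{-2}w(\xi')^{-2}\le p_1(\xi,\xi')\le Cw(\xi)^2w(\xi')^2.$$
Its transition operator $\mathsf P$ therefore satisfies the drift condition $\mathsf Pw^4\le Cw^2\le\frac12w^4+C'$. It also satisfies the minorisation $\mathsf P(\xi,\cdot)\ge c\,w(\xi)^{-2}w^{-2}\pi$, which is uniform on sublevel sets of $w$.

Under these two conditions, Harris's theorem [HM, Theorems 1.2 and 1.3] gives
$$|\mathsf P^nf-\pi(f)|\le Ce^{-4an}w^4\,\|f/w^4\|_\infty,$$
with $C$ and $a$ depending only on the constants in the conditions. Take $f=p_1(\cdot,\xi')$, for which $\pi(f)=1$. This yields (4.3). ∎

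A *perturbation* is a family $V=(V_{kl})_{k\le l}$ of complex functions $V_{kl}(\xi_k,\xi_l)$. The terms $V_{kk}$ depend on one block only. Put $\kappa=(\alpha-1)/2$ and $\ell_{kl}=(1+|k-l|)^\kappa$, and define
$$|V|_{kl}=|V|_{lk}=\max\frac{|V_{kl}|}{U_k+U_l},\qquad\|V\|=\sup_k\sum_l\ell_{kl}|V|_{kl}.$$
Let $Z_K(V)=\mathbb E\exp\sum_{k\le l,\ k,l\in K}V_{kl}$, where $\mathbb E$ refers to the chain of Lemma 4.1.

**Proposition 4.2.** *There is $\varepsilon_0>0$ such that, for $\|V\|\le\varepsilon_0$,*
$$Z_K(V)=\exp\sum_{\Gamma\subset K}\Theta_V(\Gamma),\qquad\sup_k\sum_{\Gamma\ni k}|\Theta_V(\Gamma)|(1+\operatorname{diam}\Gamma)^\kappa\le a.$$
*Here $\Theta_V(\Gamma)$ is holomorphic in $V$, real for real $V$, and translation covariant. It depends only on the $V_{kl}$ with $k,l\in\Gamma$.*

*Proof.* **Step 1: polymers.** Expand $\prod_{k\le l}(1+(e^{V_{kl}}-1))$ as a sum over graphs $G$, with loops allowed. Let $A=\{k_1<\dots<k_s\}$ be the set of endpoints of the edges of $G$. The law of $(\xi_k)_{k\in A}$ has density $\prod_ip_{k_{i+1}-k_i}$ with respect to $\pi^{\otimes A}$. Expand this density as well, writing $p_n=1+(p_n-1)$.

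A term is then a *diagram*: a graph $G$ together with a set $\mathcal N$ of pairs of consecutive elements of $A$, which we call *links*. Its value is
$$\int\prod_{kl\in G}(e^{V_{kl}}-1)\prod_{kl\in\mathcal N}(p_{l-k}-1)\,d\pi^{\otimes A},$$
and its support is $\Gamma=A\cup\bigcup_{kl\in\mathcal N}[k,l]$. A diagram is connected if $G\cup\mathcal N$ connects $A$.

The components of a diagram have disjoint supports, and the value factorises over them. Conversely, connected diagrams with disjoint supports form a diagram, because no vertex of one can lie inside a link of another. Let $z(\Gamma)$ be the total value of the connected diagrams with support $\Gamma$. Then $Z_K(V)$ is the sum of $\prod z(\Gamma)$ over families of disjoint subsets of $K$.

**Step 2: the weights are small.** Let $\Xi$ be the supremum over $k$ of
$$\sum|\text{value}|\,e^{2a|\Gamma|}(1+\operatorname{diam}\Gamma)^\kappa,$$
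where the sum runs over connected diagrams with $k\in A$. If $j\in\Gamma$, then $[k,j]\subset\Gamma$ for some $k\in A$ with $k\le j$. Hence
$$\sum_{\Gamma\ni j}|z(\Gamma)|e^{a|\Gamma|}(1+\operatorname{diam}\Gamma)^\kappa\le\frac{\Xi}{1-e^{-a}}. \tag{4.4}$$
We claim that $\Xi\le C\varepsilon$ if $\|V\|\le\varepsilon^5$ and $\varepsilon$ is small.

For a connected diagram,
$$|\Gamma|\le|A|+\sum_{kl\in\mathcal N}(l-k),\qquad(1+\operatorname{diam}\Gamma)^\kappa\le\prod_{kl\in G}\ell_{kl}\prod_{kl\in\mathcal N}\ell_{kl}.$$
Since $s(e^y-1)\le e^{sy}-1$ for $s\ge1$ and $y\ge0$,
$$\ell_{kl}|e^{V_{kl}}-1|\le\varepsilon^4\big(\exp(\varepsilon^{-4}\ell_{kl}|V|_{kl}(U_k+U_l))-1\big).$$
The graph $G$ has at least $|A|/2$ edges, and there are fewer than $|A|$ links. So the factors $\varepsilon^4$ provide one factor $\varepsilon$ for each vertex and one for each link. Each vertex lies in at most two links, so (4.3) costs at most $w^8$ per vertex.

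Put
$$y_{kl}=\varepsilon^{-4}\ell_{kl}|V|_{kl}+C\varepsilon\,\ell_{kl}\,e^{-2a|k-l|},$$
so that $\sup_k\sum_ly_{kl}\le C\varepsilon$. A pair $k<l$ may carry an edge, a link, or both. The total weight of these three options is at most $e^{y_{kl}(U_k+U_l)}-1$. Summing over the presence or absence of a loop at $i$ contributes at most $e^{2y_{ii}U_i}$.

Every connected graph contains a spanning tree. Use $e^y-1\le ye^y$ and $U_k+U_l\le2U_kU_l$ on the edges of the tree, and sum freely over the other edges. For small $\varepsilon$, all the resulting exponentials together are at most $\prod_{i\in A}e^{U_i}$. Therefore
$$\Xi\le\sup_k\sum_{\mathcal T\ni k}\ \prod_{ij\in\mathcal T}2y_{ij}\ \prod_{i\in\mathcal T}\varepsilon e^{2a}\,\pi(w^8e^UU^{d_i}),$$
where $\mathcal T$ runs over finite trees with vertices in $\mathbb Z$, and $d_i$ is the degree of $i$.

Root the tree at $k$, and let $n_i$ be the number of children of $i$. Then $\pi(w^8e^UU^{d_i})\le C\,d_i!\le C\,2^{n_i}n_i!$. With this bound inserted, let $\Xi_N$ be the supremum over $k$ of the sum over trees of depth at most $N$. Then $\Xi_0\le C\varepsilon$ and
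$$\Xi_{N+1}\le C\varepsilon\sum_{n\ge0}2^nn!\,\frac{(C\varepsilon\,\Xi_N)^n}{n!}.$$
For small $\varepsilon$, induction gives $\Xi_N\le2C\varepsilon$ for all $N$. This proves the claim.

**Step 3: conclusion.** Choose $\varepsilon$ so that the right side of (4.4) is at most $a$, and put $\varepsilon_0=\varepsilon^5$. Then the Kotecký–Preiss condition [KP] holds with size functions $a|\Gamma|$ and $d(\Gamma)=\kappa\log(1+\operatorname{diam}\Gamma)$.

Their theorem expresses $\log Z_K$ as a sum over clusters of polymers. It also bounds by $a$ the sum, over clusters containing a given site, of the absolute weight times $e^{\sum d(\Gamma)}$. Let $\Theta_V(\Gamma)$ be the total weight of the clusters whose union is $\Gamma$. The stated properties follow. ∎

By (4.2), $\|V^0\|\le C\omega_L$. **We now fix $L$ so that $\|V^0\|\le\varepsilon_0/8$.** From here on, constants may depend on $L$. Write
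$$\langle f\rangle_{K,V}=\mathbb E\big[fe^{\sum V_{kl}}\big]/Z_K(V).$$

**Corollary 4.3.** *Let $\|V\|,\|V'\|\le\varepsilon_0/2$. Let $f$ and $f'$ depend on the blocks indexed by $A\subset K$ and $A'\subset K$, respectively. The following hold with constants depending only on $\phi$, $|A|$, $|A'|$, $\|f\|_\infty$ and $\|f'\|_\infty$.*

1. *The function $V\mapsto\langle f\rangle_{K,V}$ is holomorphic and bounded by $C$. Hence it is $C$-Lipschitz on $\{\|V\|\le3\varepsilon_0/8\}$.*
2. *If $(K,V)$ and $(K',V')$ coincide within distance $R$ of $A$, then $|\langle f\rangle_{K,V}-\langle f\rangle_{K',V'}|\le CR^{-\kappa}$.*
3. $|\langle ff'\rangle_{K,V}-\langle f\rangle_{K,V}\langle f'\rangle_{K,V}|\le C\operatorname{dist}(A,A')^{-\kappa}$.

*Proof.* By linearity we may assume $f=\prod_{k\in A}f_k$, where the $f_k$ are indicator functions of single blocks, and similarly for $f'$. Add $t_kf_k$ to $V_{kk}$, with $|t_k|\le\varepsilon_0/2$, and call the result $V+t$. Then
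$$\frac{Z_K(V+t)}{Z_K(V)}=\exp\sum_{\Gamma\cap A\ne\emptyset}\big(\Theta_{V+t}(\Gamma)-\Theta_V(\Gamma)\big).$$
This ratio is bounded by $e^{2a|A|}$, and $\langle f\rangle_{K,V}$ is its mixed derivative $\prod_k\partial_{t_k}$ at $t=0$. Cauchy's estimate gives part 1.

In part 2, the two exponents differ only through sets $\Gamma$ that meet $A$ and have diameter larger than $R$. In part 3, the ratio for $A\cup A'$ factorises except for the sets $\Gamma$ that meet both $A$ and $A'$. Proposition 4.2 and Cauchy's estimate bound both errors as stated. ∎

## 5. Proof of Theorem A

**Condition 3 implies condition 2.** Take $p=2$.

**Condition 2 implies condition 1.** If $\mathcal D(\tau),\mathcal D(\tau')\le1/n$, the definition of the pressure gives
$$t\cdot(\tau(u_0)-\tau'(u_0))\le P(\phi+t\cdot u_0)+P(\phi-t\cdot u_0)-2P(\phi)+2/n.$$
Taking $|t|=n^{-1/p}$ gives $\delta_n=O(n^{1/p-1})$. The series $\sum_n n^{-1-\alpha+2/p}$ converges because $p>2/\alpha$.

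**Condition 1 implies condition 3.** By Lemma 3.1 we have $\Sigma<\infty$, so Section 4 applies.

Let $\varphi$ belong to the complexification of $\mathcal P$. Group the terms of its interaction by blocks. This defines a translation-invariant perturbation $V^\varphi$, linear in $\varphi$. Since $L$ is fixed and $\sum_j j^{\kappa-\alpha}<\infty$, we have $\|V^\varphi\|\le C\|\varphi\|$. For small $\|\varphi\|$, Proposition 4.2 gives
$$\lim_{|K|\to\infty}\frac{\log Z_K(V^0+V^\varphi)}{L|K|}=\frac1L\sum_{\min\Gamma=0}\Theta_{V^0+V^\varphi}(\Gamma).$$
The series converges uniformly, so its sum is holomorphic in $\varphi$. For real $\varphi$, (4.1) and Lemma 4.1 identify the left side as
$$P(\phi+\varphi)-P(\phi)-L^{-1}\log(\lambda_0Z_{B_0}).$$
Hence the pressure is real-analytic near $\phi$. ∎

## 6. Proof of Theorem B

**Part 1.** Condition 3 of Theorem A is open, so the critical set is closed. The pressure is a convex function of $h$, so its Laplacian in $h$ is a positive Radon measure $\sigma$ on $\mathbb R^d$.

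Fix $p\in(2/\alpha,2]$, and suppose that $\sigma(B(h,s))=O(s^{d-2+p})$ as $s\to0$. The second difference $e(t)$ in condition 2 of Theorem A is convex, non-negative, and zero at $t=0$. Its mean over the sphere of radius $s$ equals
$$c_d\int_0^s\sigma(B(h,y))\,y^{1-d}\,dy=O(s^p).$$
Moreover, $e(t)$ is at most its mean over $B(t,|t|)$, and hence at most $2^d$ times its mean over $B(0,2|t|)$. So $e(t)=O(|t|^p)$, and $\phi$ is non-critical.

Thus $\sigma$ has infinite upper $(d-2+p)$-density at every critical $h$. The set of such points has zero $(d-2+p)$-dimensional Hausdorff measure [Ma, Theorem 6.9]. Let $p\downarrow2/\alpha$.

**Part 2.** Write $M_k=M_{[0,k)}$.

*Step 1: a repulsive tail suppresses fluctuations.* We claim that, for all $\tau\in\mathcal M_{1,S}$ and $n\ge1$,
$$\sum_{k\ge1}\min(1,n/k)\,k^{-\alpha-1}\,\tau(|M_k|^2)\le C(1+n\mathcal D(\tau)). \tag{6.1}$$

Put $c_j=\tau(u_0\cdot u_j)-|\tau(u_0)|^2$. Cut $\mathbb Z$ into intervals of length $N$, give them independent configurations with law $\tau|_{[0,N)}$, and average over shifts. The resulting invariant measure has entropy at least $\mathfrak h(\tau)$.

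A pair at distance $j$ is separated with probability $\min(j,N)/N$. By the assumption on $J$, the mean of $\phi$ under the new measure is therefore
$$\tau(\phi)+\frac\beta N\sum_j\min(j,N)j^{-\alpha}c_j+O(1/N),$$
uniformly in $\tau$. Comparing with $P(\phi)$ gives
$$\beta\sum_j\min(j,N)j^{-\alpha}c_j\le C+N\mathcal D(\tau).$$
Now average over a random $N$ with $\operatorname{Prob}(N>j)=e^{-j/n}$, whose mean lies in $[n,2n]$. We obtain
$$\sum_{j\ge1}G(j)c_j\le C(1+n\mathcal D(\tau)),\qquad G(y)=n(1-e^{-y/n})y^{-\alpha}=y^{1-\alpha}\int_0^1e^{-sy/n}ds.$$

Both factors in the last expression are positive, decreasing and convex. Hence $G''(y)\ge c\min(1,n/y)\,y^{-\alpha-1}$. For $k\ge2$, the second difference $G_k=G(k+1)-2G(k)+G(k-1)$ obeys the same lower bound with $y=k$.

We have
$$G(j)=\sum_{k>j}(k-j)G_k,\qquad\operatorname{Var}_\tau M_k=kc_0'+2\sum_{1\le j<k}(k-j)c_j,$$
where $\operatorname{Var}$ denotes the trace of the covariance matrix and $c_0'=\operatorname{Var}_\tau u_0$. Since $\sum_{k\ge2}kG_k\le2G(1)\le2$, it follows that
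$$\sum_{k\ge2}G_k\operatorname{Var}_\tau M_k\le C(1+n\mathcal D(\tau)).$$
Apply this to $\bar\tau=(\tau+\mu)/2$. We have $\mathcal D(\bar\tau)=\mathcal D(\tau)/2$ and $\operatorname{Var}_{\bar\tau}M_k\ge\frac14\tau(|M_k|^2)$. This proves (6.1).

Next, write $M_n=M_{n+k}-M_k\circ S^n$ and average over $k\in[n,2n)$. This gives
$$n^{-\alpha}\tau(|M_n|^2)\le C\sum_{k=n}^{3n}k^{-\alpha-1}\tau(|M_k|^2).$$
Together with (6.1), it has two consequences:
$$\tau(Q_I)\le C\quad\text{whenever }\mathcal D(\tau)\le1/|I|,\qquad\qquad\sum_{n\text{ dyadic}}n^{-\alpha}\mu(|M_n|^2)<\infty. \tag{6.2}$$
For the second, take $\tau=\mu$ and let $n\to\infty$ in (6.1).

*Step 2: at a record scale, $\mu$ fluctuates by $s_n$.* Let $n$ be a record and $I=[0,n)$. Choose $\tau$ with $\mathcal D(\tau)\le1/n$ and $|\tau(v_0)|\ge\delta_n/3$. By (2.2), Lemma 2.1(3) and (6.2),
$$F_I(\tau)\ge-n\mathcal D(\tau)-C_0\tau(Q_I)\ge-C.$$
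Hence (3.1) gives $\tau((|M_I|/s_n)^q)\le C$. On the other hand, $\tau(|M_I|)\ge n\delta_n/3=s_n/3$. By Hölder's inequality, the event $A=\{|M_I|\ge s_n/6\}$ has $\tau(A)\ge c$.

To transfer this to $\mu$, write $\gamma_I(\cdot|\eta)=e^{H_I+W_I}/Z_I^\eta$, where $W_I$ is the centred interaction of $I$ with its complement. By Lemma 2.1,
$$|W_I|\le C\sum_{k\in\mathbb Z}(1+|k|)^{-\alpha}Q_{I+kn}.$$
So by (6.2), $|W_I|$ has bounded mean under both $\mu$ and $\tau|_I\otimes\mu|_{I^c}$.

Since $\mu$ is a Gibbs measure, and conditioning reduces entropy,
$$\int\log Z_I^\eta\,\mu(d\eta)=\operatorname{Ent}_\mu(x_I\mid x_{I^c})+\mu(H_I+W_I)\le F_I(\mu)+C\le C.$$
The last step uses (3.1) and (6.2). By convexity of the relative entropy $\operatorname{KL}$,
$$\operatorname{KL}(\tau|_I\,\|\,\mu|_I)\le\int\operatorname{KL}(\tau|_I\,\|\,\gamma_I(\cdot|\eta))\,\mu(d\eta)\le-F_I(\tau)+C\le C.$$
The left side is at least $\tau(A)\log(1/\mu(A))-\log2$. Hence $\mu(A)\ge c$, and
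$$\mu(|M_n|^2)\ge cs_n^2=cn^2\delta_n^2.$$

By (6.2), the sum $\sum_{n\text{ record}}n^{2-\alpha}\delta_n^2$ is finite. Lemma 3.1 shows that $\phi$ is non-critical. ∎

## 7. Proof of Theorem C

**Part 1.** Let $\Lambda=\bigcup_{k\in K}B_k$. For any boundary condition $\eta$,
$$\gamma_\Lambda(\cdot|\eta)\propto\exp\Big(H_\Lambda+\sum_{i\in\Lambda}(\theta_i^-+\theta_i^+)\cdot v_i+\chi^-+\chi^+\Big).$$
The fields $\theta^-$ and $\theta^+$ are produced by the spins to the left and to the right of $\Lambda$. They satisfy
$$|\theta_i^-|\le C(1+i-\min\Lambda)^{1-\alpha},\qquad|\theta_i^+|\le C(1+\max\Lambda-i)^{1-\alpha}.$$
The terms $\chi^\pm$ come from $\psi$, and are bounded functions of the two end blocks.

Choose $k_0$ so large that $\theta^-$, restricted to all but the first $k_0$ blocks, is a perturbation of norm at most $\varepsilon_0/8$. Require the same of $\theta^+$ and the last $k_0$ blocks. Add these two perturbations to $V^0$ and call the sum $V$. Then $\|V\|\le3\varepsilon_0/8$, and
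$$\gamma_\Lambda(f|\eta)=\frac{\langle fG^-G^+\rangle_{K,V}}{\langle G^-G^+\rangle_{K,V}}. \tag{7.1}$$
Here $G^\pm$ collects the rest of $\theta^\pm$, the term $\chi^\pm$, and the factor $1/e_\pm$. It depends on $k_0$ blocks at one end of $\Lambda$, and $c\le G^\pm\le C$.

Let $f$ be local and let $\Lambda\uparrow\mathbb Z$. By Corollary 4.3(3), the ratio (7.1) equals $\langle f\rangle_{K,V}+o(1)$, uniformly in $\eta$. Within a fixed distance $R$ of the support of $f$, the fields $\theta^\pm$ tend to zero. By Corollary 4.3(1), removing them there costs $o(1)$. By Corollary 4.3(2), removing them elsewhere costs $O(R^{-\kappa})$. Hence
$$\sup_\eta|\gamma_\Lambda(f|\eta)-\langle f\rangle_{K,V^0}|\to0.$$
So the Gibbs measure is unique, and $\mu=\lim_K\langle\cdot\rangle_{K,V^0}$. By (F1), the equilibrium state is unique.

Now restrict $\Phi$ to $\mathbb Z_+$ and substitute $u_i=v_i+m$. The field at site $j$ becomes $\tilde h-b_j$. So the half-line specification on $\Lambda=[0,NL)$ also has the form (7.1), with $\theta^-_j=-b_j$ and $\chi^-=0$. In particular, $G^-$ depends neither on $\eta$ nor on $N$.

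By Corollary 4.3(3), the ratio (7.1) now equals $\langle fG^-\rangle_{K,V}/\langle G^-\rangle_{K,V}+o(1)$. Removing $\theta^+$ as before shows that its dependence on $\eta$ vanishes as $N\to\infty$. By (F2), the eigenprobability $\nu$ is unique.

**Part 2.** By (F4) and uniqueness, $\nu_{[-N,N']}\to\mu$ as $N,N'\to\infty$. Shift the blocks so that one of them ends at $0$, and let $[-N,0]$ be a union of blocks.

Given $x_1,\dots,x_{N'}$, the law of the configuration in $[-N,0]$ under $\nu_{[-N,N']}$ has the form (7.1), with $\theta_i^+=\sum_{j=1}^{N'}J(j-i)v_j$. Change the condition only at sites beyond $n$, where $n\ge r$. Then $V$ and $G^+$ change by $O(n^{1-\alpha})$ in norm. By Corollary 4.3(1), the conditional law of $x_0$ changes by $O(n^{1-\alpha})$.

Averaging and passing to the limit, we get
$$|\mu(x_0\mid x_1^k)-\mu(x_0\mid y_1^l)|\le Cn^{1-\alpha}\qquad\text{whenever }k,l\ge n\text{ and }x_1^n=y_1^n.$$
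Hence $g(x)=\lim_k\mu(x_0\mid x_1^k)$ exists uniformly, and $\operatorname{var}_ng=O(n^{1-\alpha})$. It is positive because the single-site kernels of $\gamma$ are bounded below.

For the remaining claims, write $\rho\approx\rho'$ if each of the two measures has a density with respect to the other that lies in every $L^p$, $p<\infty$. By Hölder's and Jensen's inequalities, this relation is transitive and passes to marginals and to products.

By Lemma 2.1(3) and Proposition 3.3, the density of $\nu_{[-n,n)}$ with respect to $\nu_{[-n,0)}\otimes\nu_{[0,n)}$ has all positive and negative moments bounded uniformly in $n$. Take a subsequence along which $\nu_{[-n,0)}\to\nu_-^\circ$ and $\nu_{[0,n)}\to\nu_+^\circ$. These limits are Gibbs measures for the centred interactions on the two half-lines.

The moment bounds pass to the limit, as one sees by testing Hölder's inequality on local functions. Writing $\mu_-$ for the marginal of $\mu$ on $-\mathbb N$, we obtain
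$$\mu\approx\nu_-^\circ\otimes\nu_+^\circ,\qquad\mu_\pm\approx\nu_\pm^\circ,\qquad\mu\approx\mu_-\otimes\mu_+. \tag{7.2}$$

Finally, condition the density $d\mu/d(\mu_-\otimes\mu_+)$, under $\mu_-\otimes\mu_+$, on the coordinates in $-\mathbb N\cup[n,\infty)$. The unique Gibbs measure is tail trivial. So by reverse martingale convergence and Fubini's theorem, this conditional expectation tends to $1$ in $L^1$. That is the weak Bernoulli property.

**Part 3.** We first prove that every finitely supported field $\theta=(\theta_i)$ satisfies
$$\mu(e^{\theta\cdot v})\le e^{C\|\theta\|_2^2},\qquad\text{where }\theta\cdot v=\sum_i\theta_i\cdot v_i. \tag{7.3}$$

For real $V$ with $\|V\|\le3\varepsilon_0/8$, differentiate $\langle v_i\rangle_{K,V}$ in the direction of an arbitrary field bounded by $1$. Corollary 4.3(1) and Cauchy's estimate give
$$\sum_j\|\operatorname{Cov}_{K,V}(v_i,v_j)\|\le C.$$
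By Schur's test, $\operatorname{Var}_{K,V}(\theta\cdot v)\le C\|\theta\|_2^2$.

Suppose first that $\sup_i|\theta_i|\le c_1$ for a small constant $c_1$. Then the variance bound applies to the second derivative of $s\mapsto\log\langle e^{s\theta\cdot v}\rangle_{K,V^0}$ on $[0,1]$. Letting $K\uparrow\mathbb Z$ and using $\mu(v_i)=0$ gives (7.3). For general $\theta$, the sites with $|\theta_i|>c_1$ contribute at most $C\|\theta\|_2^2$ to $|\theta\cdot v|$, so (7.3) holds again.

Consequently, $\theta\mapsto\theta\cdot v$ and $\theta\mapsto e^{\theta\cdot v}$ extend to continuous maps from $\ell^2$ to every $L^p(\mu)$, $p<\infty$. By (7.2), the same holds for $\nu_\pm^\circ$ and fields supported on the corresponding half-line.

*Suppose $b\in\ell^2$.* Truncate $b$ at $n$ and tilt $\nu_+^\circ$ by the truncated factor $e^{-b\cdot v}$. The normalised measures converge in total variation. By (F4), the limit is a Gibbs measure for $\Phi$ on $\mathbb Z_+$. By uniqueness,
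$$\nu\propto e^{-b\cdot v}\nu_+^\circ. \tag{7.4}$$
Hence $\nu\approx\nu_+^\circ\approx\mu_+$, and by (F3) the density $f_+=d\mu_+/d\nu$ is an eigenfunction. If $f$ is any integrable eigenfunction, then $f\nu$ is an invariant measure absolutely continuous with respect to the ergodic measure $\mu_+$. So $f$ is a multiple of $f_+$.

*Suppose $b\notin\ell^2$.* Let $\mathsf E_j^\circ$ and $\mathsf E_j$ be the single-site kernels of $\nu_+^\circ$ and $\nu$. They differ by the tilt $e^{-b_j\cdot v_j}$. Put
$$Y_j^\circ=b_j\cdot v_j-\mathsf E_j^\circ(b_j\cdot v_j),\qquad Y_j=b_j\cdot v_j-\mathsf E_j(b_j\cdot v_j),\qquad N_n=\sum_{j<n}|b_j|^2.$$
The single-site probabilities are bounded below, and $u(E)$ lies in no affine hyperplane. Differentiating along the tilt therefore gives the pointwise bound $Y_j-Y_j^\circ\ge c|b_j|^2$.

For $j\ne k$, changing $x_j$ changes $Y_k$ by at most $C|b_k||j-k|^{-\alpha}$. Since $\mathsf E_jY_j=0$, it follows that
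$$|\nu(Y_jY_k)|\le C|b_j||b_k||j-k|^{-\alpha}.$$
Hence $\nu((\sum_{j<n}Y_j)^2)\le CN_n$. In the same way, $\nu_+^\circ((\sum_{j<n}Y_j^\circ)^2)\le CN_n$.

Since $N_n\to\infty$, the event $\{\sum_{j<n}Y_j^\circ>-cN_n/2\}$ has probability tending to $1$ under $\nu_+^\circ$ and to $0$ under $\nu$. Thus $\nu\perp\nu_+^\circ$, and so $\nu\perp\mu_+$ by (7.2).

If $f\neq0$ were an integrable eigenfunction, then $\mathcal L_\phi|f|\ge e^{P(\phi)}|f|$. The two sides have the same integral, so $|f|$ would be an eigenfunction too. By (F3) and uniqueness, this would give $\mu_+\ll\nu$, a contradiction.

**Part 4.** Let $\alpha>3/2$. Then $b\in\ell^2$. For $x\in X_+$ and $i<0$, put
$$\theta_i(x)=\sum_{j\ge0}J(j-i)v_j(x).$$
Since $|\theta_i(x)|\le C|i|^{1-\alpha}$, the map $x\mapsto\theta(x)$ is continuous into $\ell^2$, and its truncations converge uniformly in $x$. Let $\chi(y,x)$ be the sum of the translates of $\psi$ that meet both half-lines. By Part 3, the function
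$$k(x)=\int e^{\theta(x)\cdot v(y)+\chi(y,x)}\,\nu_-^\circ(dy)$$
is continuous and positive.

Tilt $\nu_-^\circ\otimes\nu_+^\circ$ by $e^{\theta\cdot v+\chi}$, with $\theta$ truncated to $i\ge-n$. The normalised measures converge in total variation. By (F4), the limit is a Gibbs measure for $\Phi$, so it equals $\mu$. Hence $\mu_+\propto k\,\nu_+^\circ$. Together with (7.4), this gives $f_+=k_+e^{b\cdot v}$, where $k_+$ is a constant multiple of $k$.

If $\sum_j|b_j|<\infty$, this function is continuous. It then satisfies the eigenvalue equation everywhere, because $\nu$ has full support.

Conversely, suppose there is a continuous eigenfunction. Then $f_+$ is essentially bounded, so $b\cdot v\le C$ almost everywhere. Changing finitely many coordinates preserves $\nu$-null sets. Hence, for every $n$,
$$\sum_{j<n}\max_{a\in E}\,b_j\cdot(u(a)-m)\le C-\sum_{j\ge n}b_j\cdot v_j\qquad\nu\text{-almost everywhere}.$$
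The last sum tends to zero in probability. Since $\mu$ gives positive mass to every letter, $m$ is an interior point of the convex hull of $u(E)$. So the $j$th maximum is at least $c|b_j|$, and $\sum_j|b_j|<\infty$. ∎
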